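\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\wh}{\widehat}
\newcommand{\Fin}{F_{\mathrm{in}}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}

\title[Phase mixing without loss for the Hartree equation]{Phase mixing without loss for the semiclassical Hartree equation: all Penrose-stable interactions and the sharp range of dimensions}
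\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Small Sobolev perturbations of translation-invariant steady states of the Hartree equation are considered, uniformly in the Planck constant. In every dimension $d\geq2$, the uniform Penrose condition is shown to imply scattering and the density decay of the free flow, with no loss of derivatives. No decay of the Fourier transform of the interaction is assumed, so the contact interaction and its classical limit, the Vlasov--Benney equation, are included. In dimension one, an echo cascade shows that the density estimate fails at every finite regularity. The Hartree solutions are also shown to converge to the Vlasov solution at the rate $\hbar^2$, uniformly in time.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Hartree equation}
In the mean-field approximation, an infinite gas of fermions in $\R^d$ is described by a self-adjoint operator $\gamma(t)$ on $L^2(\R^d)$ solving the \textit{Hartree equation}
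\[
i\hbar\p_t\gamma=\Big[-\frac{\hbar^2}{2}\Delta+w*\rho_\gamma,\gamma\Big],\qquad\rho_\gamma(t,x)=\gamma(t,x,x).
\]
The interaction $w$ is real and enters only through its Fourier transform, a measurable function with $\wh w(-k)=\overline{\wh w(k)}$. Each non-negative $g\in L^1\cap L^\infty(\R^d)$ gives a steady state $\gamma_g=(2\pi\hbar)^dg(-i\hbar\nabla)$, and $Q=\gamma-\gamma_g$ solves
\begin{equation}\label{NH}
i\hbar\p_tQ=\Big[-\frac{\hbar^2}{2}\Delta+w*\rho_Q,\,Q+\gamma_g\Big],\qquad Q(0)=Q_{\mathrm{in}}.
\end{equation}
The value $\hbar=0$ refers throughout to the Vlasov equation
\begin{equation}\label{NV}
\p_tf+v\cdot\nabla_xf-\nabla_x(w*\rho_f)\cdot\nabla_v(g+f)=0,\qquad\rho_f=\int f\,dv.
\end{equation}
When $w$ is a multiple of the Dirac mass, these are the cubic Schr\"odinger equation for mixed states and the Vlasov--Benney equation. Set
\[
S_\hbar(y):=\frac2\hbar\sin\frac{\hbar y}{2},\qquad S_0(y):=y,\qquad\wh{\mathscr L}(t,k):=\wh w(k)S_\hbar(t|k|^2)\wh g(tk).
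\]
The stability assumption is the one used by Smith~\cite{S1}.

\begin{definition}[Uniform Penrose condition]
The pair $(w,g)$ satisfies the uniform Penrose condition if, for some $c_{\mathrm P}>0$,
\begin{equation}\label{Penrose}
\Big|1+\int_0^\infty e^{-\lambda t}\wh{\mathscr L}(t,k)\,dt\Big|\geq c_{\mathrm P}\qquad\text{for all }\operatorname{Re}\lambda\geq0,\ k\in\R^d,\ \hbar\in(0,1].
\end{equation}
\end{definition}

For the steady states considered below, \eqref{Penrose} extends to $\hbar=0$ by dominated convergence. This paper determines the dimensions in which \eqref{Penrose} implies nonlinear phase mixing in finite regularity, uniformly in $\hbar$.

\subsection{Existing results}
At fixed $\hbar$, asymptotic stability of $\gamma_g$ was proved by Lewin and Sabin~\cite{LS} in two dimensions, and extended in~\cite{CHP,CdS,BHS}. Pointwise phase-mixing estimates are due to You~\cite{You} and, with a small exchange term, to Nguyen and You~\cite{NY}. These results are not uniform as $\hbar\to0$. Uniform estimates are known near vacuum~\cite{HH} and for the linearised Coulomb problem~\cite{BGLN}.

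The closest result is that of Smith~\cite[Theorem~1.6]{S1}, which extends the method of Bedrossian, Masmoudi and Mouhot~\cite{BMM} to \eqref{NH}. With
\[
M:=\lceil(d+1)/2\rceil,
\]
it assumes \eqref{Penrose}, $d\geq3$, $w\in L^1$ and $|\wh w(k)|\lesssim\jb k^{-M+1/2}$. For small data with $N_0$ derivatives it gives scattering and $|\wh\rho(t,k)|\lesssim\jb{k,kt}^{-\sigma_1}$, uniformly in $\hbar$, where $d+8\leq\sigma_1<N_0-3d/2-7/2$. In~\cite{S2}, Smith deduced convergence to the Vlasov equation for $d=3$ and $|\wh w(k)|\lesssim\jb k^{-2}$. The rate is $\hbar^2$ on bounded time intervals and $|\log\hbar|^{-1/3}$ uniformly in time.

For the screened Vlasov--Poisson system, the regularity required in~\cite{BMM} was greatly lowered by Han-Kwan, Nguyen and Rousset~\cite{HNR}, and dimension two was reached by Huang, Nguyen and Xu~\cite{HNX}. These works need less regularity than is assumed here, but they use classical characteristics and the smoothing of the screened kernel. In dimension one, Wei~\cite{Wei} proved stability of the vacuum in Gevrey regularity. For the Vlasov--Benney equation, Han-Kwan and Rousset proved well-posedness for Penrose-stable Sobolev data~\cite{HR} and justified the semiclassical limit~\cite{HR2}, in both cases locally in time. No global result near Penrose-stable states appears to have been available for this equation.

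\subsection{Wigner formulation and norms}
Let $W[Q](x,v)=(2\pi\hbar)^{-d}\int e^{-iv\cdot y/\hbar}Q(x+\frac y2,x-\frac y2)\,dy$ be the Wigner transform. The \textit{profile} of a solution is the real function
\[
F(t):=W\big[e^{-i\frac\hbar2t\Delta}Q(t)e^{i\frac\hbar2t\Delta}\big]\quad(\hbar>0),\qquad F(t,x,v):=f(t,x+tv,v)\quad(\hbar=0).
\]
Its Fourier transform is $\wh F(\zeta)=\cF F(\zeta)=\int e^{-ik\cdot x-i\eta\cdot v}F\,dxdv$, where $\zeta=(k,\eta)$. For $\ell\in\R^d$, write
\[
\ell_t:=(\ell,t\ell),\qquad\ell_t^\perp:=(-t\ell,\ell),\qquad\text{so that}\quad\ell_t^\perp\cdot\zeta=\ell\cdot(\eta-tk),\quad\jb{k_t}=\jb{k,kt}.
\]
Given $U=U(t,\ell)$, define
\begin{equation}\label{Bdef}
\begin{aligned}
\cF(B_t[U]F)(\zeta)&:=-\frac1{(2\pi)^d}\int U(t,\ell)S_\hbar(\ell_t^\perp\cdot\zeta)\wh F(\zeta-\ell_t)\,d\ell,\\
\cF(B_t[U]g)(\zeta)&:=-U(t,k)S_\hbar\big(k\cdot(\eta-tk)\big)\wh g(\eta-tk).
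\end{aligned}
\end{equation}
As computed in~\cite[Section~1.8]{S1} and~\cite{BMM}, equations \eqref{NH} and \eqref{NV} both take the form
\begin{equation}\label{profile}
\p_tF=B_t[\wh w\wh\rho\,](g+F),\qquad\wh\rho(t,k)=\wh F(t,k_t),\qquad F(0)=\Fin,
\end{equation}
where $\rho$ is the density of the perturbation. The norms used are
\[
\norm F_{H^a_M}^2:=\sum_{|\alpha|\leq M}\norm{\jb\zeta^a\p_\eta^\alpha\wh F}_{L^2}^2,\qquad
\norm F_{H^a_{M,M}}^2:=\sum_{|\alpha|,|\beta|\leq M}\norm{\jb\zeta^a\p_k^\beta\p_\eta^\alpha\wh F}_{L^2}^2,
\]
with the analogous definition of $\norm g_{H^a_M}$, and
\[
\norm U_{X^a}:=\sup_{t\geq0}\norm{\jb{k_t}^aU(t,k)}_{L^\infty_k}.
\]
Applied to $W[Q]$, the first two are equivalent, uniformly in $\hbar$, to the quantum norms $\mathcal H^a_M$ and $\mathcal H^a_{M,M}$ of~\cite{S1}. Pointwise statements hold for almost every $k$. If $\wh w$ is continuous then so is $\wh\rho$, and the density estimates hold for every $k$.

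\begin{remark}[Uniqueness for $\hbar>0$]\label{unique}
Since $|S_\hbar|\leq2/\hbar$, for bounded $\wh w$ the right-hand side of \eqref{profile} is the sum of a bounded linear and a bounded bilinear map for the norm $\norm{\wh F}_{L^1_kL^\infty_\eta}$. By Gr\"onwall's lemma, solutions which are locally bounded in this norm are unique. The norm is controlled by that of $H^a_M$ when $a>d/2$.
\end{remark}

\subsection{Main results}

\begin{theorem}[Nonlinear phase mixing without loss]\label{main}
Let $d\geq2$ and
\[
\sigma>\sigma_*:=2d+M+3,\qquad0\leq\sigma_0<\sigma-d-M-1.
\]
Let $g\in H^{\sigma+2}_M(\R^d;\R_+)$ and $w$ satisfy \eqref{Penrose}. If $g\equiv0$, assume also that $\wh w$ is bounded. Then there exist $C,\ep_0>0$, independent of $\hbar\in[0,1]$, such that for every real $\Fin$ with
\[
\norm\Fin_{H^\sigma_{M,M}}\leq\ep\leq\ep_0,
\]
equation \eqref{profile} has a global real solution with the following properties.
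\begin{itemize}
\item Density decay: for $t\geq0$ and $k\in\R^d$,
\begin{equation}\label{T1}
|\wh\rho(t,k)|\leq C\ep\jb{k,kt}^{-\sigma}.
\end{equation}
\item Scattering: for some $F(\infty)\in H^{\sigma_0}_M$ and all $t\geq0$,
\begin{equation}\label{T2}
\norm{F(t)-F(\infty)}_{H^{\sigma_0}_M}\leq C\ep\jb t^{-d/2}.
\end{equation}
\end{itemize}
For $\hbar>0$ the solution is unique in the class of Remark~\ref{unique}. For $\hbar=0$ it is unique among real solutions in $C([0,\infty);H^0_M)$ satisfying \eqref{T1}.
\end{theorem}

\begin{remark}
Taking $\sigma=N_0$ recovers~\cite[Theorem~1.6]{S1}. Theorem~\ref{main} goes beyond it in four respects.
\begin{enumerate}
\item Dimension two is included.
\item For $g\not\equiv0$, nothing is assumed about $w$ except \eqref{Penrose}. The proof uses boundedness of $\wh w$, which follows from \eqref{Penrose} by Lemma~\ref{bounded}.
\item The exponent in \eqref{T1} equals the regularity of the data. It cannot be raised, even at $t=0$, as is seen by taking for $\wh\Fin$ a pair of bumps at $\pm(k,0)$ with $|k|$ large.
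\item Less regularity is needed. For $d=3$, the condition $N_0>19$ becomes $\sigma>11$.
\end{enumerate}
Neither the threshold $\sigma_*$ nor the range of $\sigma_0$ is claimed to be optimal.
\end{remark}

\begin{remark}[Contact interactions]
Let $\wh w\equiv c$. Then \eqref{Penrose} holds if $g\equiv0$ or if $|c|$ is small. It also holds for every $c>0$ when $g$ is a Maxwellian. Indeed, the integral in \eqref{Penrose} then depends only on $\lambda/|k|$ and $\hbar|k|$, and is $O(1/(\hbar|k|))$. For $\hbar|k|\leq R$, its values are among those produced at $\hbar=1$ by a Schwartz kernel whose Fourier transform is non-negative and equals $c$ on $\{|k|\leq R\}$. Such kernels satisfy \eqref{Penrose} by~\cite[Section~2.2]{S1}. Theorem~\ref{main} therefore gives global existence and Landau damping near Maxwellians for the defocusing Vlasov--Benney equation in all dimensions $d\geq2$.
\end{remark}

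The restriction on the dimension cannot be removed, whatever finite loss of derivatives is allowed.

\begin{theorem}[Failure in one dimension]\label{oned}
Let $d=1$. Let $g\in H^2_1(\R;\R_+)$ and $w$ satisfy \eqref{Penrose}, with $\wh w$ real, bounded, continuous and nowhere zero. For every $\sigma\geq0$ and $\ep>0$ there is $c>0$ with the following property. For all sufficiently small $\hbar>0$, there is a real Schwartz function $\Fin$ with $\norm\Fin_{H^\sigma_{1,1}}\leq\ep$ whose solution exists on $[0,2/\hbar]$ and satisfies
\[
\sup_{0\leq t\leq2/\hbar,\ k\in\R}\jb{k,kt}^9|\wh\rho(t,k)|\geq c\hbar^{-1/2}.
\]
\end{theorem}

This covers the screened Coulomb and contact interactions. The exponent $9$ is the value at $d=1$ of the smallest exponent $d+8$ in~\cite{S1}. As in~\cite{S1} and Theorem~\ref{main}, no sign condition is imposed on $\gamma_g+Q_{\mathrm{in}}$.

For equal initial data, the last result replaces the logarithmic rate of~\cite{S2} by $\hbar^2$.

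\begin{theorem}[Semiclassical limit]\label{semi}
In the setting of Theorem~\ref{main}, let $0<\kappa<\sigma-\sigma_*$, and decrease $\ep_0$ if necessary. Let $F^\hbar$ and $F^0$ be the solutions with parameters $\hbar\in(0,1]$ and $0$, for data of size at most $\ep$, and set
\[
\mathfrak d:=\ep\hbar^2+\norm{\Fin^\hbar-\Fin^0}_{H^{\kappa+1}_{M,M}}.
\]
Then $\norm{\wh\rho^{\,\hbar}-\wh\rho^{\,0}}_{X^\kappa}\leq C\mathfrak d$. If $0\leq b<\kappa-d-M$, then also
\[
\sup_{0\leq t\leq\infty}\norm{F^\hbar(t)-F^0(t)}_{H^b_M}\leq C\mathfrak d.
\]
\end{theorem}

\subsection{Fixed-point scheme}
Fix $\kappa\in(0,\sigma-\sigma_*)$, and then $N$ and $r$ such that
\begin{equation}\label{params}
d+2+\kappa<N<r-1,\qquad\sigma_0+1\leq r<\sigma-d-M.
\end{equation}
Implicit constants may depend on these parameters and on $w$ and $g$, but never on $\hbar$. A \textit{potential} is a function $V\in X^\sigma$ with $V(t,-\ell)=\overline{V(t,\ell)}$. Given a potential, let $F_V$ solve the linear problem
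\begin{equation}\label{linear}
\p_tF_V=B_t[V](g+F_V),\qquad F_V(0)=\Fin,
\end{equation}
and remove the linear response of the background from its density:
\begin{equation}\label{Ndef}
\cN[V](t,k):=\wh{F_V}(t,k_t)-\int_0^t\cF(B_s[V]g)(k_t)\,ds.
\end{equation}
If $V=\wh w\phi$, the integral in \eqref{Ndef} equals $-\cL\phi$, where $\cL\phi(t,k):=\int_0^t\wh{\mathscr L}(t-s,k)\phi(s,k)\,ds$. The following three propositions are proved in Sections~\ref{seclinear}, \ref{secenergy} and~\ref{secdensity}, respectively.

\begin{proposition}[Linear damping]\label{propA}
Let $d\geq1$ and $a\geq0$. Suppose that $\wh w$ is bounded, $g\in H^{a+2}_M$ and \eqref{Penrose} holds. Then $\cG:=(I+\cL)^{-1}$ has the form
\[
\cG\phi(t,k)=\phi(t,k)-\int_0^t\mathscr G(t-s,k)\phi(s,k)\,ds,\qquad\sup_k\int_0^\infty\jb{tk}^a|\mathscr G(t,k)|\,dt\lesssim1.
\]
In particular, $\cG$ is bounded on $X^b$ for $0\leq b\leq a$.
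\end{proposition}

\begin{proposition}[Profile bounds]\label{propB}
If $\norm V_{X^\sigma}\leq\nu$ and $\norm\Fin_{H^\sigma_{M,M}}\leq\nu$, with $\nu$ sufficiently small, then $F=F_V$ satisfies
\begin{equation}\label{Fbounds}
\norm{F(t)}_{H^r_M}\lesssim\nu,\qquad|\wh F(t,\zeta)|\lesssim\nu\jb\zeta^{-N},
\end{equation}
and $\norm{\p_tF(t)}_{H^{r-1}_M}\lesssim\nu\jb t^{-d/2-1}$.
\end{proposition}

\begin{proposition}[Density bounds]\label{propC}
If $V,V_1,V_2$ and $\Fin$ are as in Proposition~\ref{propB}, then
\begin{align}
\norm{\cN[V]}_{X^\sigma}&\lesssim\norm\Fin_{H^\sigma_{M,M}}+\nu^2,\label{top}\\
\norm{\cN[V_1]-\cN[V_2]}_{X^\kappa}&\lesssim\nu\norm{V_1-V_2}_{X^\kappa}.\label{lip}
\end{align}
\end{proposition}

The main point is \eqref{top}. In~\cite{BMM,S1}, the density is controlled through a higher norm of the profile, and the decay of $\wh w$ pays for the extra derivatives. Here the profile is estimated only at the lower regularity $r$. To bound the density at frequency $\jb{k_t}\sim\Lambda$, the potential is split at a frequency slightly below $\Lambda$. The low part is kept in the propagator, where it is smooth enough to cause no loss. The high part is treated as a source. Its effect is bounded by the same echo kernel as for the free flow, because the propagator moves frequencies slowly. An energy estimate with a moving weight proves this, and takes the place of the characteristics used in~\cite{HNR,HNX}.

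\subsection{Deduction of Theorem~\ref{main}}
By Lemma~\ref{bounded}, $\wh w$ is bounded. For $K\geq1$, let $\mathcal B$ be the set of potentials $\phi$ with $\norm\phi_{X^\sigma}\leq K\ep$. It is complete for the metric of $X^\kappa$. Define
\[
\Psi(\phi):=\cG\cN[\wh w\phi].
\]
The symmetry under $k\mapsto-k$ is preserved because $F_V$, $g$ and $w$ are real. Propositions~\ref{propA} and~\ref{propC}, with $\nu=(1+\norm{\wh w}_{L^\infty})K\ep$, give
\[
\norm{\Psi(\phi)}_{X^\sigma}\leq C_1(\ep+K^2\ep^2),\qquad\norm{\Psi(\phi_1)-\Psi(\phi_2)}_{X^\kappa}\leq C_1K\ep\norm{\phi_1-\phi_2}_{X^\kappa}.
\]
For any fixed $K\geq2C_1$ and sufficiently small $\ep$, the map $\Psi$ is thus a contraction of $\mathcal B$. By \eqref{Ndef}, $\phi=\Psi(\phi)$ is equivalent to $\phi(t,k)=\wh{F_V}(t,k_t)$ with $V=\wh w\phi$. The fixed point therefore gives a solution of \eqref{profile} satisfying \eqref{T1}. Integrating the bound on $\p_tF$ in Proposition~\ref{propB} gives \eqref{T2}.

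Conversely, a real solution satisfying \eqref{T1} solves the linear problem \eqref{linear}, whose $L^2$ solutions are unique. Its density is then a fixed point of $\Psi$, and so is unique. For $\hbar>0$, Remark~\ref{unique} applies since $r>d/2$.\qed

\section{Linearised phase mixing}\label{seclinear}

\subsection{Boundedness of the interaction}
Long-range interactions are known to violate the Penrose condition; see the discussion in~\cite{NY}. The following form of this fact is needed.

\begin{lemma}\label{bounded}
If $g\in L^1$, $\wh g(0)>0$ and \eqref{Penrose} holds, then $\wh w$ is bounded.
\end{lemma}
\begin{proof}
Let $\Phi(z,\omega)=\int_0^\infty e^{-zu}u\,\wh g(u\omega)\,du$. Taking $\lambda=z|k|$ and $\hbar\to0$ in \eqref{Penrose} gives $|1+\wh w(k)\Phi(z,k/|k|)|\geq c_{\mathrm P}$ for $\operatorname{Re}z>0$. Fix $0<\theta<c_{\mathrm P}/2$. Since $\wh g$ is bounded and continuous, $z^2\Phi(z,\omega)\to\wh g(0)$ as $|z|\to\infty$ in the sector $|\arg z|\leq\pi/2-\theta$, uniformly in $|\omega|=1$.

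If $|\wh w(k_j)|\to\infty$, choose $z_j$ in this sector with $z_j^2=-e^{i\theta_j}\wh w(k_j)\wh g(0)$ and $|\theta_j|\leq2\theta$. Then $\limsup_j|1+\wh w(k_j)\Phi(z_j,k_j/|k_j|)|\leq2\theta$, a contradiction.
\end{proof}

\subsection{The Green function}
\begin{proof}[Proof of Proposition~\ref{propA}]
Fix $k\neq0$ and set $K(u)=|k|^{-1}\wh{\mathscr L}(u/|k|,k)\mathbf 1_{u>0}$, so that $|K(u)|\lesssim|u||\wh g(uk/|k|)|$. As $M>d/2$, the Sobolev embedding on unit balls along the line $\R k$ gives
\[
\norm{\jb u^{a+1}K}_{L^2}\lesssim\norm g_{H^{a+2}_M}.
\]
The Laplace transform $\widetilde K$ thus belongs to the Hardy space $H^2$ of the right half-plane, with boundary values bounded in the Sobolev space $H^{a+1}(\R)$. By \eqref{Penrose}, $\widetilde K/(1+\widetilde K)$ also belongs to the Hardy space. By the Paley--Wiener theorem, it is the Laplace transform of some $R\in L^2(0,\infty)$, and $R+K*R=K$.

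On $\{|1+z|\geq c_{\mathrm P}\}$, the function $z/(1+z)$ agrees with a smooth function on $\R^2$ which vanishes at the origin. Composition with such a function preserves bounded subsets of $H^n(\R)$ for $n>1/2$, by Moser's estimate~\cite[Chapter~13]{Taylor}. Hence $\norm{\jb u^{a+1}R}_{L^2}\lesssim1$, and so $\norm{\jb u^aR}_{L^1}\lesssim1$. Take $\mathscr G(t,k)=|k|R(|k|t)$. Boundedness on $X^b$ follows from $\jb{k_t}\lesssim\jb{k_s}\jb{(t-s)k}$.
\end{proof}

\section{Energy estimates on the density matrix}\label{secenergy}
In Sections~\ref{secenergy}--\ref{secsemi} the hypotheses of Theorem~\ref{main} are in force, so that $2\leq M\leq d$. The letter $V$ denotes a potential with $\norm V_{X^\sigma}\leq\nu$, where $\nu$ is small. In an integral of the form \eqref{Bdef} at time $t$, the abbreviation $\zeta'=\zeta-\ell_t$ is used.

\subsection{Preliminary bounds}
Since $\ell_t^\perp\cdot\ell_t=0$ and $|\ell_t^\perp|=|\ell_t|=\jb t|\ell|$,
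\begin{equation}\label{Sbounds}
|S_\hbar(\ell_t^\perp\cdot\zeta)|\leq|\ell_t^\perp\cdot\zeta|\leq|\ell_t|\min\{|\zeta|,|\zeta'|\},\qquad|S_\hbar^{(j)}|\leq1\quad(j\geq1).
\end{equation}
Rescaling $\ell$ by $\jb t$ shows that, for $p<a-d$,
\begin{equation}\label{moments}
\norm{\jb{\ell_t}^pU(t)}_{L^1_\ell}\lesssim\jb t^{-d}\norm U_{X^a},\qquad\norm{|\ell|\jb{\ell_t}^pU(t)}_{L^2_\ell}\lesssim\jb t^{-d/2-1}\norm U_{X^a}.
\end{equation}
For a weight $A(\zeta)>0$, define $\norm\cdot_A$ and $\norm\cdot_{A,*}$ by replacing $\jb\zeta^a$ with $A$ in the norms of $H^a_M$ and $H^a_{M,M}$, respectively. Every weight below varies by a bounded factor on unit balls. The local Sobolev embedding therefore gives
\begin{equation}\label{embed}
\norm{A\wh G}_{L^2_kL^\infty_\eta}\lesssim\norm G_A,\qquad\norm{A\wh G}_{L^\infty}\lesssim\norm G_{A,*}.
\end{equation}

\begin{lemma}\label{source}
If $a\leq\sigma$ and $0\leq b<a-d-M$, then
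\[
\norm{B_t[U]g}_{H^b_M}\lesssim\jb t^{-d/2-1}\norm U_{X^a},\qquad\norm{B_t[U]F}_{H^b_M}\lesssim\jb t^{-d}\norm U_{X^a}\norm F_{H^{b+1}_M}.
\]
\end{lemma}
\begin{proof}
For $|\alpha|\leq M$, the Leibniz rule and \eqref{Sbounds} give
\begin{align}
|\p_\eta^\alpha\cF(B_t[U]g)|&\lesssim|k|\jb k^{M-1}|U(t,k)|\jb{\eta-tk}\sum_{|\beta|\leq M}|\p^\beta\wh g(\eta-tk)|,\label{gpoint}\\
|\p_\eta^\alpha\cF(B_t[U]F)|&\lesssim\sum_{|\beta|\leq M}\int\jb{\ell_t}^M|U(t,\ell)|\jb{\zeta'}|\p_\eta^\beta\wh F(\zeta')|\,d\ell.\nonumber
\end{align}
Now use $\jb\zeta\lesssim\jb{k_t}\jb{\eta-tk}$ in the first line, $\jb\zeta\lesssim\jb{\ell_t}\jb{\zeta'}$ and Minkowski's inequality in the second, and \eqref{moments}.
\end{proof}

\subsection{Weighted estimates for the propagator}
Let $\cU_V(t,s)$ be the propagator of $\p_tG=B_t[V]G$ on $L^2(\R^{2d})$. For $\hbar>0$ the generator is bounded and skew-adjoint. For $\hbar=0$ it is a bounded, Lipschitz, divergence-free vector field. The next lemma combines the cancellation used in~\cite[Section~4]{S1} with a weight decreasing in time, in the spirit of Alinhac's ghost weight~\cite{Alinhac}.

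\begin{lemma}\label{energy}
Let $p<\sigma-d$. Let $A(\tau,\zeta)>0$ be locally Lipschitz for $s\leq\tau\leq t$, with $\Gamma:=-(1+\tau)^2\p_\tau A/A$ bounded and non-negative. Write $L=\jb{\ell_\tau}$, $\zeta'=\zeta-\ell_\tau$ and $q=A(\tau,\zeta)/A(\tau,\zeta')$. Suppose that, whenever $V(\tau,\ell)\neq0$,
\begin{equation}\label{hyp}
L^Mq\leq C_0L^p,\qquad|\ell_\tau^\perp\cdot\zeta|\,|q-q^{-1}|\leq C_0L^p\Big(1+\sqrt{\Gamma(\tau,\zeta)\Gamma(\tau,\zeta')}\Big).
\end{equation}
If $\nu$ is small in terms of $C_0,p,\sigma,d$, then
\[
\norm{\cU_V(\tau,s)H}_{A(\tau)}\leq2\norm H_{A(s)},\qquad s\leq\tau\leq t.
\]
If also $L^{2M}q\leq C_0L^p$, the same holds for the norms $\norm\cdot_{A,*}$.
\end{lemma}
\begin{proof}
Let $\hbar>0$. The generator is then bounded on the weighted space, which justifies the following computation. Put $G=\cU_V(\tau,s)H$, and let $u_\alpha=\p^\alpha\wh G$ range over the derivatives appearing in the norm. In $\frac12\frac d{d\tau}\norm{Au_\alpha}_{L^2}^2$, the term in which no derivative falls on $S_\hbar$ is a constant multiple of
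\[
\operatorname{Re}\iint A(\zeta)^2J(\zeta,\ell)\,d\ell d\zeta,\qquad J(\zeta,\ell):=V(\tau,\ell)S_\hbar(\ell_\tau^\perp\cdot\zeta)\overline{u_\alpha(\zeta)}u_\alpha(\zeta').
\]
Since $S_\hbar$ is odd and $\ell_\tau^\perp\cdot\zeta=\ell_\tau^\perp\cdot\zeta'$, one has $J(\zeta',-\ell)=-\overline{J(\zeta,\ell)}$. Thus $A(\zeta)^2$ may be replaced by
\[
\tfrac12\big(A(\zeta)^2-A(\zeta')^2\big)=\tfrac12(q-q^{-1})A(\zeta)A(\zeta').
\]
By \eqref{Sbounds}, the other terms of the Leibniz rule have integrands bounded by a multiple of $|V|L^Mq\,|Au_\alpha|(\zeta)|Au_\beta|(\zeta')$ with $\beta<\alpha$. For the starred norm, $L^M$ is replaced by $L^{2M}$. Now \eqref{hyp}, the Cauchy--Schwarz inequality in $\zeta$ and \eqref{moments} give
\[
\frac12\frac d{d\tau}\norm G_A^2\leq\Big(\frac{C\nu}{\jb\tau^d}-\frac1{(1+\tau)^2}\Big)\sum_\alpha\int\Gamma|Au_\alpha|^2\,d\zeta+\frac{C\nu}{\jb\tau^d}\norm G_A^2.
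\]
As $d\geq2$, the first term is non-positive for small $\nu$, and Gr\"onwall's lemma concludes.

As $\hbar\to0$ with $V$ and $H$ fixed, the solutions converge weakly in $L^2$, at each time, to the solution for $\hbar=0$. Indeed, the generators converge on test functions, and $L^2$ solutions of the limiting transport equation are unique. The estimate passes to the limit by lower semicontinuity.
\end{proof}

Suppose that $A$ is a constant multiple of $m^n$, where $n\geq0$ and $m>0$ is $1$-Lipschitz. Let $m_+$ and $m_-$ be the larger and the smaller of $m(\zeta)$ and $m(\zeta')$. Since $1-y^{2n}\leq(1+2n)(1-y)$ on $(0,1]$,
\begin{equation}\label{qbound}
|q-q^{-1}|\leq(1+2n)\Big(\frac{m_+}{m_-}\Big)^n\frac{|\ell_\tau|}{m_+}.
\end{equation}
For $m=1+|\zeta|$ and $n=b$, this and \eqref{Sbounds} give \eqref{hyp} with $p=b+M$. Hence
\begin{equation}\label{Sobolev}
\norm{\cU_V(t,s)H}_{H^b_M}\lesssim\norm H_{H^b_M},\qquad0\leq b\leq r,\quad0\leq s\leq t.
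\end{equation}

\subsection{Bounds on the profile}
\begin{proof}[Proof of Proposition~\ref{propB}]
Duhamel's formula reads
\[
F(t)=\cU_V(t,0)\Fin+\int_0^t\cU_V(t,s)B_s[V]g\,ds.
\]
The $H^r_M$ bound follows from \eqref{Sobolev} and Lemma~\ref{source}. The same lemma then bounds $\p_tF$, since $d\geq d/2+1$.

For the pointwise bound, integrate \eqref{linear} in time. The Sobolev embedding gives $|\wh\Fin(\zeta)|\lesssim\nu\jb\zeta^{-\sigma}$ and $|\wh g(\eta)|\lesssim\jb\eta^{-\sigma-2}$, so
\[
\jb\zeta^r\int_0^t|\cF(B_s[V]g)(\zeta)|\,ds\lesssim\nu\int_0^\infty|k|\jb{\eta-sk}^{r-\sigma-1}\,ds\lesssim\nu.
\]
It remains to integrate $I(s,\zeta):=\int|V(s,\ell)||\ell_s||\zeta'||\wh F(s,\zeta')|\,d\ell$. The Cauchy--Schwarz inequality, \eqref{moments} and \eqref{embed} give
\[
I(s,\zeta)\lesssim\nu^2\jb\zeta^{1-r}\jb s^{-1},
\]
and hence $|\wh F(t,\zeta)|\lesssim\nu\jb\zeta^{1-r}\log(2+t)$. Inserting this into the definition of $I$ and using the $L^1$ bound in \eqref{moments} gives
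\[
I(s,\zeta)\lesssim\nu^2\jb\zeta^{2-r}\jb s^{-2}\log(2+s).
\]
Take the geometric mean of the two bounds, with weight $\min\{1,r-1-N\}>0$ on the second. The result is integrable in $s$, with integral $O(\nu^2\jb\zeta^{-N})$.
\end{proof}

\section{Estimates on the density}\label{secdensity}
Fix $(t,k)$ throughout this section.

\subsection{Control of resonances}
For $0\leq s\leq t$, set
\[
D(s):=\frac{|k|(t-s)}{\jb s},\qquad\ell^*(s):=\frac{1+ts}{\jb s^2}\,k.
\]
Direct computation gives
\begin{equation}\label{geometry}
|k_t-\ell_s|^2=D(s)^2+\jb s^2|\ell-\ell^*(s)|^2,\qquad D'(s)=-\frac{|\ell^*(s)|}{\jb s}.
\end{equation}
Thus $D(s)$ is the distance from $k_t$ to the plane $\{\ell_s:\ell\in\R^d\}$, and it decreases in $s$.

The next lemma bounds the echo kernel of~\cite{BMM} with no help from $\wh w$. On bounded time intervals, the underlying gain of a derivative is that of the averaging lemma in~\cite{HR}. For the screened kernel and $d\geq2$, a related $L^2$ bound is proved in~\cite{HL}.

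\begin{lemma}\label{echo}
Let $d\geq1$ and $\beta>d+2$. Uniformly in $t$ and $k$,
\[
\int_0^t\!\int\frac{|k|(t-s)\big(|\ell|+\jb s^{-1}\big)}{\jb{k_t-\ell_s}^\beta}\,d\ell ds\lesssim\begin{cases}1,&d\geq2,\\\jb t,&d=1.\end{cases}
\]
\end{lemma}
\begin{proof}
Substitute $\ell=\ell^*+y/\jb s$. By \eqref{geometry}, the inner integral is at most a multiple of
\[
D\jb s^{1-d}\Big(|\ell^*|\jb D^{d-\beta}+\jb s^{-1}\jb D^{d+1-\beta}\Big)\leq\jb s^{2-d}|D'|\jb D^{d+1-\beta}+\jb s^{-d}.
\]
Since $D$ is monotone, $\int_0^t|D'|\jb D^{d+1-\beta}\,ds\lesssim1$.
\end{proof}

\subsection{Frequency localisation of the propagator}
For $H\in H^0_M$, define
\[
\cE_{V,s}H:=\int_s^t\cF\big(B_\tau[V]\cU_V(\tau,s)H\big)(k_t)\,d\tau,
\]
so that
\begin{equation}\label{Edef}
\cF(\cU_V(t,s)H)(k_t)=\wh H(k_t)+\cE_{V,s}H.
\end{equation}
Since $\ell_\tau^\perp\cdot k_t=(t-\tau)\ell\cdot k$, writing $G(\tau)=\cU_V(\tau,s)H$ gives
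\begin{equation}\label{Ebasic}
|\cE_{V,s}H|\leq|k|(t-s)\int_s^t\!\int|\ell||V(\tau,\ell)||\wh G(\tau,k_t-\ell_\tau)|\,d\ell d\tau.
\end{equation}
By \eqref{moments}, \eqref{embed} and \eqref{Sobolev}, $\cE_{V,s}$ is a bounded linear functional on $H^0_M$. It is small on functions concentrated near a frequency $\ell_s$ far from $k_t$.

\begin{lemma}\label{local}
For all $0\leq s\leq t$, $\ell\in\R^d$ and $y\in\R^{2d}$,
\[
|\cE_{V,s}H|\lesssim\frac{\nu|k|(t-s)}{\jb s^{d/2}\jb{k_t-\ell_s}^N}\sum_{|\alpha|\leq M}\big\|\jb{\zeta-\ell_s}^N\p_\eta^\alpha\big(e^{-iy\cdot\zeta}\wh H\big)\big\|_{L^2_\zeta}.
\]
\end{lemma}
\begin{proof}
Multiplying $\wh G$ by $e^{-iy\cdot\zeta}$ replaces $V$ by the potential $e^{-iy\cdot\ell_\tau}V(\tau,\ell)$, which has the same norm. It therefore suffices to treat $y=0$.

\textit{Step 1: a moving weight.} Put $D=D(s)$ and
\[
\varphi(x):=\begin{cases}(1+x)^{-N},&x\geq0,\\2-(1+|x|)^{-1},&x<0,\end{cases}\qquad A(\tau,\zeta):=\varphi\Big(|\zeta-k_t|-\frac D{2(1+\tau)}\Big).
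\]
Then $\varphi(x)\sim(1+x_+)^{-N}$, where $x_+=\max\{x,0\}$. The function $\psi:=-\varphi'/\varphi$ is comparable to $\jb x^{-1}$ for $x\geq0$ and to $\jb x^{-2}$ for $x<0$.

To check \eqref{hyp}, let $x$ and $x'$ be the arguments of $\varphi$ at $\zeta$ and $\zeta'$. Then $\Gamma(\tau,\zeta)=\frac D2\psi(x)$, $|x-x'|\leq L$ and $q+q^{-1}\lesssim L^N$. Because $D(\tau)\leq D$ for $s\leq\tau\leq t$,
\[
|\ell_\tau^\perp\cdot\zeta|\leq|\ell_\tau|\big(D(\tau)+|\zeta-k_t|\big)\leq L(2D+x_+).
\]
If $|x|\geq2L$, then $\psi\sim\psi(x)$ between $x$ and $x'$, so $|\log q|\lesssim L\psi(x)\lesssim1$. As $x_+\psi(x)\lesssim1$,
\[
|\ell_\tau^\perp\cdot\zeta||q-q^{-1}|\lesssim L^2(D+x_+)\psi(x)\lesssim L^2\Big(1+D\sqrt{\psi(x)\psi(x')}\Big).
\]
If $|x|<2L$, then $\psi(x),\psi(x')\gtrsim L^{-2}$, and
\[
|\ell_\tau^\perp\cdot\zeta||q-q^{-1}|\lesssim L^{N+1}(D+L)\lesssim L^{N+3}\Big(1+D\sqrt{\psi(x)\psi(x')}\Big).
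\]
Since $M\geq2$, \eqref{hyp} holds with $p=N+M+1$, and $p<\sigma-d$ by \eqref{params}. The constant $C_0$ does not depend on $s,t,k$. Lemma~\ref{energy} gives $\norm{G(\tau)}_{A(\tau)}\leq2\norm H_{A(s)}$.

\textit{Step 2: conclusion.} One has $A(\tau,\zeta)\gtrsim\jb{\zeta-k_t}^{-N}$. Thus \eqref{Ebasic}, the Cauchy--Schwarz inequality, \eqref{moments} and \eqref{embed} yield
\[
|\cE_{V,s}H|\lesssim\nu|k|(t-s)\int_s^t\jb\tau^{-d/2-1}\norm{G(\tau)}_{A(\tau)}\,d\tau\lesssim\nu|k|(t-s)\jb s^{-d/2}\norm H_{A(s)}.
\]
For the frequency $\ell$ in the statement, \eqref{geometry} gives $|k_t-\ell_s|\geq D$. Therefore
\[
\tfrac12|k_t-\ell_s|\leq\big(|\zeta-k_t|-\tfrac D2\big)_++|\zeta-\ell_s|,
\]
which implies $A(s,\zeta)\lesssim\jb{k_t-\ell_s}^{-N}\jb{\zeta-\ell_s}^N$.
\end{proof}

\subsection{Control of the reaction term}
For $U\in X^\sigma$, define
\[
\cR_{V,F}[U](t,k):=\int_0^t\Big\{\cF\big(B_s[U]F(s)\big)(k_t)+\cE_{V,s}B_s[U]\big(g+F(s)\big)\Big\}\,ds.
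\]
By \eqref{Edef},
\begin{equation}\label{Rid}
\int_0^t\cF\big(\cU_V(t,s)B_s[U](g+F(s))\big)(k_t)\,ds=\int_0^t\cF(B_s[U]g)(k_t)\,ds+\cR_{V,F}[U](t,k).
\end{equation}

\begin{lemma}\label{reaction}
Let $F$ be any function satisfying \eqref{Fbounds}. Then
\[
|\cR_{V,F}[U](t,k)|\lesssim\nu U^*,\qquad U^*:=\operatorname*{ess\,sup}_{0\leq s\leq t,\ \ell\in\R^d}\frac{|U(s,\ell)|}{\jb{k_t-\ell_s}^\kappa}.
\]
In particular, $\norm{\cR_{V,F}[U]}_{X^\kappa}\lesssim\nu\norm U_{X^\kappa}$.
\end{lemma}
\begin{proof}
The second claim follows from the first and $\jb{k_t}\lesssim\jb{k_t-\ell_s}\jb{\ell_s}$. Since $N-\kappa>d+2$, Lemma~\ref{echo} reduces the first claim to bounding each of the three terms in the integrand by a multiple of
\begin{equation}\label{target}
\nu U^*\int\frac{|k|(t-s)(|\ell|+\jb s^{-1})}{\jb{k_t-\ell_s}^{N-\kappa}}\,d\ell.
\end{equation}
For $\cF(B_s[U]F)(k_t)$, this follows at once from the pointwise bound in \eqref{Fbounds}. The other two terms are decomposed using
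\[
S_\hbar(x)=x\int_{-1/2}^{1/2}e^{i\theta\hbar x}\,d\theta.
\]
The integrals below converge in $H^0_M$ because $U\in X^\sigma$, so $\cE_{V,s}$ may be applied under the integral sign.

\textit{The term containing $F$.} Write
\[
B_s[U]F=-\frac1{(2\pi)^d}\iint U(s,\ell)H_{\ell,\theta}\,d\theta d\ell,\qquad\wh H_{\ell,\theta}(\zeta)=e^{i\theta\hbar\ell_s^\perp\cdot\zeta}\,\ell_s^\perp\cdot(\zeta-\ell_s)\,\wh F(s,\zeta-\ell_s).
\]
Apply Lemma~\ref{local} with $y=\theta\hbar\ell_s^\perp$. The sum on its right-hand side is $O(|\ell|\jb s\norm F_{H^{N+1}_M})$, and $N+1<r$. Hence
\[
|\cE_{V,s}H_{\ell,\theta}|\lesssim\nu^2\jb s^{1-d/2}|k|(t-s)|\ell|\jb{k_t-\ell_s}^{-N}.
\]
As $d\geq2$, this gives \eqref{target}.

\textit{The term containing $g$.} Write $\zeta=(k',\eta)$, and insert $1=c_d\jb s^d\int\mathbf 1_{\{|k'-\ell|\leq1/\jb s\}}\,d\ell$. This gives $B_s[U]g=-c_d\jb s^d\iint H'_{\ell,\theta}\,d\theta d\ell$, where
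\[
\wh{H'_{\ell,\theta}}(k',\eta)=\mathbf 1_{\{|k'-\ell|\leq1/\jb s\}}U(s,k')e^{i\theta\hbar k'\cdot(\eta-sk')}\,k'\cdot(\eta-sk')\,\wh g(\eta-sk').
\]
Apply Lemma~\ref{local} with $y=(0,\theta\hbar\ell)$. Each $\eta$-derivative of the combined exponential costs at most $|k'-\ell|\leq1$. On the support,
\[
|\zeta-\ell_s|\leq1+|\eta-sk'|,\qquad|k'||U(s,k')|\lesssim(|\ell|+\jb s^{-1})\jb{k_t-\ell_s}^\kappa U^*.
\]
The sum in Lemma~\ref{local} is therefore at most a multiple of
\[
\jb s^{-d/2}(|\ell|+\jb s^{-1})\jb{k_t-\ell_s}^\kappa U^*\norm g_{H^{N+1}_M}.
\]
The two factors $\jb s^{-d/2}$ cancel $\jb s^d$, which again gives \eqref{target}.
\end{proof}

\subsection{The estimate at top order}
\begin{proof}[Proof of Proposition~\ref{propC}]
The difference $G=F_{V_1}-F_{V_2}$ solves
\[
\p_tG=B_t[V_1]G+B_t[V_1-V_2](g+F_{V_2}),\qquad G(0)=0.
\]
By \eqref{Rid}, $\cN[V_1]-\cN[V_2]=\cR_{V_1,F_{V_2}}[V_1-V_2]$, so Lemma~\ref{reaction} gives \eqref{lip}.

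For \eqref{top}, fix $\Lambda\in\{1,2,4,\dots\}$ and consider $(t,k)$ with $\Lambda\leq\jb{k_t}<2\Lambda$. Set
\[
\mu:=\Lambda^{1-\kappa/\sigma},\qquad V^\flat(s,\ell):=V(s,\ell)\mathbf 1_{\{\jb{\ell_s}\leq\mu\}},\qquad V^\sharp:=V-V^\flat.
\]
Both parts are potentials of norm at most $\nu$. The function $F=F_V$ solves
\[
\p_sF=B_s[V^\flat]F+B_s[V^\flat]g+B_s[V^\sharp](g+F).
\]
Duhamel's formula for $\cU_{V^\flat}$, together with \eqref{Edef} and \eqref{Rid}, gives
\begin{equation}\label{split}
\cN[V](t,k)=\cF\big(\cU_{V^\flat}(t,0)\Fin\big)(k_t)+\int_0^t\cE_{V^\flat,s}B_s[V^\flat]g\,ds+\cR_{V^\flat,F}[V^\sharp](t,k).
\end{equation}

\textit{Step 1: the high frequencies.} If $\jb{\ell_s}\geq\Lambda/2$, then $|V^\sharp(s,\ell)|\lesssim\nu\Lambda^{-\sigma}$. Otherwise $|k_t-\ell_s|\geq\Lambda/2$, and
\[
\jb{k_t-\ell_s}^{-\kappa}|V^\sharp(s,\ell)|\lesssim\nu\Lambda^{-\kappa}\mu^{-\sigma}=\nu\Lambda^{-\sigma}.
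\]
By Lemma~\ref{reaction}, the last term of \eqref{split} is $O(\nu^2\Lambda^{-\sigma})$.

\textit{Step 2: weights adapted to $V^\flat$.} For $a\in\{\sigma,\sigma+1\}$, let
\[
m(\zeta):=\mu+\min\{|\zeta|,\Lambda\},\qquad A_a:=(m/\mu)^{a\sigma/\kappa}.
\]
For $0\leq y\leq\Lambda$ one has $y/\mu\leq y^{\kappa/\sigma}$. Moreover $m(k_t)\geq\Lambda$, and $m$ changes by a factor of at most two over a distance $\mu$. Consequently,
\begin{equation}\label{Aprops}
A_a(\zeta)\lesssim\jb\zeta^a\quad\text{for all }\zeta,\qquad A_a(\zeta)\gtrsim\Lambda^a\quad\text{for }|\zeta-k_t|\leq\mu.
\end{equation}
On the support of $V^\flat$ one has $m_+/m_-\leq2$. Thus $q\lesssim1$ and, by \eqref{qbound}, $|q-q^{-1}|\lesssim|\ell_\tau|/m_+$. Also $q=1$ unless $\min\{|\zeta|,|\zeta'|\}\leq\Lambda$, in which case this minimum is at most $m_+$. By \eqref{Sbounds}, $|\ell_\tau^\perp\cdot\zeta||q-q^{-1}|\lesssim L^2$. Lemma~\ref{energy} therefore applies to $V^\flat$ and $A_a$, for both norms, with $p=2M<\sigma-d$ and with $C_0$ independent of $\Lambda$.

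\textit{Step 3: the initial data.} By \eqref{embed}, \eqref{Aprops} and Step 2,
\[
\Lambda^\sigma\big|\cF(\cU_{V^\flat}(t,0)\Fin)(k_t)\big|\lesssim\norm{\cU_{V^\flat}(t,0)\Fin}_{A_\sigma,*}\lesssim\norm\Fin_{H^\sigma_{M,M}}.
\]

\textit{Step 4: the background.} If $\jb{k'_s}\leq\mu$, then
\[
A_{\sigma+1}(k',\eta)\lesssim A_{\sigma+1}(0,\eta-sk')\lesssim\jb{\eta-sk'}^{\sigma+1}.
\]
Hence \eqref{gpoint} and \eqref{moments} give
\[
\norm{B_s[V^\flat]g}_{A_{\sigma+1}}\lesssim\nu\jb s^{-d/2-1}\norm g_{H^{\sigma+2}_M}.
\]
When \eqref{Ebasic} is used with $V^\flat$, only frequencies within distance $\mu$ of $k_t$ occur, and $|k|(t-s)\leq2\Lambda$. By \eqref{moments}, \eqref{embed}, \eqref{Aprops} and Step 2,
\[
|\cE_{V^\flat,s}B_s[V^\flat]g|\lesssim\Lambda\cdot\nu\Lambda^{-\sigma-1}\norm{B_s[V^\flat]g}_{A_{\sigma+1}}\lesssim\nu^2\Lambda^{-\sigma}\jb s^{-d/2-1}.
\]
This is integrable in $s$, and \eqref{top} follows from \eqref{split}.
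\end{proof}

The proof of Theorem~\ref{main} is now complete.

\section{The semiclassical limit}\label{secsemi}
\begin{proof}[Proof of Theorem~\ref{semi}]
Use the given $\kappa$ in \eqref{params}. All operators are taken with parameter $\hbar$, except $B^0$, which has parameter $0$. Let $V^\hbar=\wh w\wh\rho^{\,\hbar}$, $V^0=\wh w\wh\rho^{\,0}$, $U=V^\hbar-V^0$ and $G=F^\hbar-F^0$. Then
\[
\p_tG=B_t[V^\hbar]G+B_t[U](g+F^0)+E,\qquad E:=(B_t-B_t^0)[V^0](g+F^0).
\]
The error $E$ is given by \eqref{Bdef} with $S_\hbar(x)$ replaced by $e(x)=S_\hbar(x)-x$, and $|e^{(j)}(x)|\lesssim\hbar^2|x|^{(3-j)_+}$ for all $j\geq0$. By \eqref{params}, $\kappa+4<r$ and $\kappa+3<N$. The proof of Lemma~\ref{source}, with three derivatives on $g$ and $F^0$ in place of one, gives
\[
\norm{E(s)}_{H^{\kappa+1}_M}\lesssim\ep\hbar^2\jb s^{-d/2-1}.
\]
The pointwise bounds on $\wh g$ and $\wh{F^0}$ give
\begin{align*}
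|\wh E(s,k_t)|&\lesssim\hbar^2|V^0(s,k)||k|^3\jb{(t-s)k}^{1-\sigma}+\ep\hbar^2\int|V^0(s,\ell)||\ell_s|^3\jb{k_t-\ell_s}^{3-N}\,d\ell\\
&\lesssim\ep\hbar^2\jb{k_t}^{-\kappa}\big(|k|\jb{(t-s)k}^{-2}+\jb s^{-d}\big).
\end{align*}
Let $Z$ solve $\p_tZ=B_t[V^\hbar]Z+E$ with $Z(0)=G(0)$. By \eqref{Sobolev}, $\norm{Z(t)}_{H^{\kappa+1}_M}\lesssim\mathfrak d$. Integrate the equation for $Z$ at the frequency $k_t$. Using \eqref{moments} and \eqref{embed},
\[
|\wh Z(t,k_t)|\lesssim\frac{\mathfrak d}{\jb{k_t}^\kappa}+\frac{|k|t}{\jb{k_t}^{\kappa+1}}\int_0^t\norm{|\ell|\jb{\ell_s}^{\kappa+1}V^\hbar(s)}_{L^2_\ell}\norm{Z(s)}_{H^{\kappa+1}_M}\,ds\lesssim\frac{\mathfrak d}{\jb{k_t}^\kappa}.
\]
Now
\begin{equation}\label{Gformula}
G(t)=Z(t)+\int_0^t\cU_{V^\hbar}(t,s)B_s[U](g+F^0(s))\,ds.
\end{equation}
By \eqref{Rid}, the difference $\phi=\wh\rho^{\,\hbar}-\wh\rho^{\,0}$ satisfies
\[
(I+\cL)\phi=\wh Z(t,k_t)+\cR_{V^\hbar,F^0}[\wh w\phi].
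\]
Proposition~\ref{propA} and Lemma~\ref{reaction} give $\norm\phi_{X^\kappa}\lesssim\mathfrak d+\ep\norm\phi_{X^\kappa}$. The last term is finite by \eqref{T1} and can be absorbed. The bound on $G$ follows from \eqref{Gformula}, \eqref{Sobolev} and Lemma~\ref{source} with $a=\kappa$. It extends to $t=\infty$ because both profiles converge in $H^{r-1}_M$.
\end{proof}

\section{An echo cascade in one dimension}
This section proves Theorem~\ref{oned} by showing that the factor $\jb t$ in Lemma~\ref{echo} can be gained any prescribed number of times. The idea of perturbing a small wave by a much smaller one at high frequency comes from the echo chains of Bedrossian~\cite{Bed} and Zillinger~\cite{Z} on the torus.

\subsection{The initial data}
Fix an integer $n\geq\max\{\sigma,1\}$. Let $\chi$ be smooth and supported in $[0,1]$, with $0\leq\chi\leq1$ and $\chi=1$ on $[\frac14,\frac34]$. A small width $h\in(0,1)$ will be chosen depending on $n,w,g$, and then a small amplitude $\ep_1$. Finally $\Lambda:=1/\hbar$ is taken large. Set $T=2\Lambda$ and
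\[
\chi_0(k,\eta):=\chi\big(-2n(k+1)\big)\chi\Big(\frac\eta h\Big),\qquad\chi_1(k,\eta):=\chi(k-n-1)\chi\Big(\frac{\eta-\Lambda}h\Big).
\]
Define real Schwartz functions by $\wh f_j(\zeta)=\chi_j(\zeta)+\chi_j(-\zeta)$, and let
\[
\Fin:=\ep_1f_0+\delta f_1,\qquad\delta:=\Lambda^{-n-17/2}.
\]
Since $\delta\Lambda^\sigma\to0$, the bound $\norm\Fin_{H^\sigma_{1,1}}\leq\ep$ holds for $\ep_1$ small and $\Lambda$ large.

The function $\wh f_0$ vanishes unless $k\eta<0$, so $\wh f_0(k_t)=0$ for $t\geq0$. Thus $G=F-\ep_1f_0$ satisfies $\wh\rho(t,k)=\wh G(t,k_t)$ and
\begin{equation}\label{1dsystem}
\p_tG=B_t[\wh w\wh\rho\,](g+\ep_1f_0+G),\qquad(I+\cL-\cK)\wh\rho=\phi_0+\mathcal Q.
\end{equation}
Here $\phi_0(t,k)=\delta\wh f_1(k_t)$, $\mathcal Q(t,k)=\int_0^t\cF(B_s[\wh w\wh\rho\,]G)(k_t)\,ds$ and
\begin{equation}\label{Kdef}
\cK\phi(t,k):=-\frac{\ep_1}{2\pi}\int_0^t\!\int\wh w(\ell)\phi(s,\ell)S_\hbar\big(\ell k(t-s)\big)\wh f_0(k_t-\ell_s)\,d\ell ds.
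\end{equation}
If $0\leq s\leq t$ and $\chi_0(k_t-\ell_s)\neq0$, then
\begin{equation}\label{steps}
1<\ell-k<1+\tfrac1{2n},\qquad0<kt-\ell s<h.
\end{equation}
In particular $kt>\ell s\geq ks$, which forces $k>0$. By symmetry, the other half of $\wh f_0$ contributes only for $k<0$. In both cases $|\ell|\geq|k|+1$, so each echo lowers $|k|$ by at least one.

\subsection{Reduction to the linear cascade}
In this subsection, constants may depend on $n$ and $h$, but not on $\Lambda$ or $\ep_1\leq1$. Let
\[
\Theta(k):=\Lambda^{|k|}\jb k^2,\qquad\norm\phi_\Theta:=\sup_{t\leq T',\,k}\Theta(k)|\phi(t,k)|,
\]
where $T'\leq T$. In \eqref{Kdef} one has $\Theta(k)\leq\Lambda^{-1}\Theta(\ell)$. Lemma~\ref{echo} therefore gives
\[
\norm{\cK\phi}_\Theta\lesssim\ep_1\Lambda^{-1}\jb T\norm\phi_\Theta\lesssim\ep_1\norm\phi_\Theta.
\]
The operator $\cG$ is bounded for this norm by Proposition~\ref{propA} with $a=0$. For small $\ep_1$, the series
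\[
(I+\cL-\cK)^{-1}=\sum_{j\geq0}(\cG\cK)^j\cG
\]
thus converges and is bounded uniformly in $\Lambda$ and $T'$.

Let $R=\norm{\wh\rho}_\Theta$ and $Y=\sup_{t\leq T',\,k,\eta}\Theta(k)|\wh G(t,k,\eta)|$. Initially, $\Theta|\wh G|\lesssim\delta\Lambda^{n+2}=\Lambda^{-13/2}$. Since $|S_\hbar|\leq2\Lambda$ and $\Theta^{-1}*\Theta^{-1}\lesssim\Theta^{-1}$, the quadratic term contributes $O(\Lambda^2RY)$ to both $Y$ and $\norm{\mathcal Q}_\Theta$. The term containing $g$ contributes $O(\Lambda^2R)$ to $Y$. In the term containing $f_0$, one has $\Theta(k)\lesssim\Lambda^{3/2}\Theta(\ell)$ and $\int|\wh f_0(\zeta-\ell_s)|\,d\ell\lesssim\jb s^{-1}$. Its contribution to $Y$ is therefore $O(\Lambda^{5/2}R\log\Lambda)$. Hence \eqref{1dsystem} implies
\[
R\lesssim\Lambda^{-13/2}+\Lambda^2RY,\qquad Y\lesssim\Lambda^{-13/2}+\Lambda^3R+\Lambda^2RY.
\]
As $R\leq Y$, the same bounds show that Picard iteration gives a solution with $\wh G$ continuous, for as long as $Y$ stays finite, and that $Y$ is continuous in $T'$. This solution belongs to the class of Remark~\ref{unique}.

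For large $\Lambda$, the assumption $Y\leq\Lambda^{-3}$ gives $R\lesssim\Lambda^{-13/2}$, and then $Y\lesssim\Lambda^{-7/2}$. By continuity, the solution exists on $[0,T]$ and obeys these bounds there. In particular, $\norm{\mathcal Q}_\Theta\lesssim\Lambda^{-8}$, so that
\begin{equation}\label{approx}
\wh\rho(t,k)=\sum_{j\geq0}(\cG\cK)^j\cG\phi_0(t,k)+O(\Lambda^{-9})\qquad\text{for }t\leq T,\ |k|\geq1.
\end{equation}

\subsection{Growth of the cascade}
The constants $C_n$ and $c_n$ below depend only on $n,w,g$. Let
\[
\Omega:=\{(t,k):k\geq1,\ 0\leq kt\leq\Lambda+(n+1)h\}.
\]
By \eqref{steps}, the values of $\cL\phi$ and $\cK\phi$ on $\Omega$ depend only on the values of $\phi$ on $\Omega$. Both operators preserve the space $\mathcal X$ of bounded functions on $\Omega$ which vanish unless $kt\geq\Lambda$ and $k<n+2$. Give $\mathcal X$ the supremum norm. Then $\phi_0\in\mathcal X$, with norm at most $\delta$.

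The bound $|\wh{\mathscr L}(t,k)|\lesssim tk^2$ and, in \eqref{Kdef}, the substitution $\eta'=\ell s$ give
\[
\norm\cL_{\mathcal X\to\mathcal X}\leq C_nh^2,\qquad\norm\cK_{\mathcal X\to\mathcal X}\leq C_n\ep_1h\Lambda.
\]
In particular, $\norm{\cG-I}_{\mathcal X\to\mathcal X}\leq C_nh^2$ for small $h$. On $\Omega$, the $j$-th term in \eqref{approx} vanishes unless $k<n+2-j$, so only $j\leq n$ contribute. It follows that
\begin{equation}\label{series}
\Big\|\sum_{j\geq0}(\cG\cK)^j\cG\phi_0-\cK^n\phi_0\Big\|_{\mathcal X}\leq C_nh^2\,\delta(\ep_1h\Lambda)^n+C_n\delta\Lambda^{n-1}.
\end{equation}

It remains to bound $\cK^n\phi_0$ from below. When $\cK$ acts on $\mathcal X$ and $\Lambda$ is large, \eqref{steps} gives
\[
\ell k(t-s)=(\ell-k)\ell s+\ell(kt-\ell s)\in[\Lambda,2\Lambda],\qquad\text{so}\qquad S_\hbar\big(\ell k(t-s)\big)\geq\Lambda/2.
\]
Moreover, $\wh w$ has constant sign and is bounded away from zero on $[1,n+2]$. The integrand of the $2n$-fold integral defining $\cK^n\phi_0$ therefore has constant sign. Evaluate this integral at the point of $\Omega$ given by
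\[
k^*=\tfrac54,\qquad k^*t^*=\Lambda+\tfrac12(n+1)h.
\]
Parametrise the $i$-th step by $\ell-k=1+\alpha_i/(2n)$ and $kt-\ell s=h\beta_i$. The condition $0\leq s\leq t$ then holds automatically, and $d\ell\,ds=h(2n\ell)^{-1}d\alpha_id\beta_i$. Restrict the integral to the set where all $\alpha_i$ and $\beta_i$ lie within $1/(4n)$ of $1/2$. On this set every factor $\chi$, including those in $\phi_0$, equals one. Hence
\[
|\cK^n\phi_0(t^*,k^*)|\geq c_n\delta(\ep_1h\Lambda)^n.
\]
Choose $h$ so that $C_nh^2\leq c_n/2$. Since $\delta\Lambda^n=\Lambda^{-17/2}$, estimates \eqref{approx} and \eqref{series} give, for large $\Lambda$,
\[
|\wh\rho(t^*,k^*)|\geq\tfrac14c_n(\ep_1h)^n\Lambda^{-17/2}.
\]
As $t^*\leq T$ and $\jb{k^*,k^*t^*}\geq\Lambda=1/\hbar$, Theorem~\ref{oned} follows.\qed

\end{document}
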